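\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}\newcommand{\W}{\mathbb W}\newcommand{\OO}{\mathbb O}
\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}\newcommand{\K}{\mathcal K}\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cP}{\mathcal P}\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}\newcommand{\sV}{\mathsf V}\newcommand{\sZ}{\mathsf Z}
\newcommand{\Kt}{K^{\rm top}}\newcommand{\KU}{\underline{KU}}
\newcommand{\cEnd}{\mathcal End}\newcommand{\eps}{\varepsilon}
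\newcommand{\Dol}{\mathrm{Dol}}\newcommand{\dR}{\mathrm{dR}}\newcommand{\Bet}{\mathrm{Bet}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\re}{Re}

\title[Integral mirror symmetry for quasi-BPS categories]{Integral mirror symmetry for quasi-BPS categories of Higgs bundles, connections and local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
P\u adurariu and Toda proved that, under coprimality assumptions, the quasi-BPS categories of Higgs bundles for the dual pairs GL/GL and SL/PGL have the same rational topological K-theory. We prove this symmetry with integral coefficients and for every rank, Euler characteristic and weight, and we extend it to connections and to local systems.

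The extension comes from a nonabelian Hodge theorem: the Dolbeault, de Rham and Betti quasi-BPS categories have equivalent topological K-theory spectra. For local systems, the mirror categories themselves are in general not equivalent.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Mirror symmetry for Higgs bundles and local systems}
Fix a smooth complex projective curve $C$ of genus $g\geq2$, an integer $r\geq2$, and a group $G\in\{\GL(r),\SL(r),\PGL(r)\}$ with Langlands dual $\check G$. An integer $\chi$ gives three derived moduli stacks
\[\M_G^{\Dol}(\chi),\qquad \M_G^{\dR}(\chi),\qquad \M_G^{\Bet}(\chi).\]
They parametrize semistable Higgs bundles of Euler characteristic $\chi$, connections with a scalar residue at one point, and local systems with scalar monodromy around that point.

For $\chi$ and $w$ prime to $r$, Hausel--Thaddeus \cite{HT} identified the de Rham spaces for $(G,\chi)$ and $(\check G,w)$ as an SYZ mirror pair. They predicted that the stringy Hodge numbers agree, in the de Rham and Dolbeault settings. This was established in \cite{GWZ} and again in \cite{MS1}; see \cite{Hau} for the Betti form of the prediction. Under the same coprimality assumption, Groechenig--Shen \cite{GS} compared the integral K-theory of the two sides.

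\subsection{Quasi-BPS categories}
For general $\chi$ the stacks are singular. P\u adurariu--Toda \cite{PTa} introduced the \emph{quasi-BPS categories}
\[\T_G^{\Dol}(\chi)_w\subset D^b(\M_G^{\Dol}(\chi))_w,\qquad w\in\Z,\]
and conjectured that Langlands duality exchanges $\chi$ and $w$. Their definition also makes sense for connections and local systems; see \cite{BPT} and Definition~\ref{def:T}. The main theorem of \cite{PT} is a rational equivalence
\begin{equation}\label{eq:PT}
\Kt\big(\T_{\check G}^{\Dol}(w)_{-\chi}\big)_{\mathbb Q}\simeq \Kt\big(\T_G^{\Dol}(\chi)_w\big)_{\mathbb Q}
\end{equation}
in two cases:
\begin{itemize}
\item $G=\GL(r)$ and $\gcd(r,\chi,w)=1$, for the reduced categories;
\item $G=\SL(r)$, $\chi=r(1-g)$ and $\gcd(r,w)=1$.
\end{itemize}
Further rational cases appear in \cite[Section~1]{PTc}, and Toda \cite{To} proved a categorical duality over an open subset of the Hitchin base. In \cite[Section~1.5]{PT} it is asked whether \eqref{eq:PT} holds integrally, and whether it holds for all quasi-BPS categories.

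\subsection{Main theorem}
We answer both questions, and we show that the symmetry is not confined to Higgs bundles.

\begin{thm}[Theorem~\ref{thm:dual}]\label{thm:main}
Let $\chi,w$ be arbitrary integers and let $\star,\star'\in\{\Dol,\dR,\Bet\}$. There is an equivalence of spectra
\[\Kt\big(\T_{\check G}^{\star'}(w)_{-\chi}\big)\simeq \Kt\big(\T_G^{\star}(\chi)_w\big).\]
For $G=\GL(r)$, the Dolbeault categories may be replaced by the reduced ones.
\end{thm}

The three kinds of moduli stacks are related by the following nonabelian Hodge theorem.

\begin{thm}[Propositions~\ref{prop:hod} and~\ref{prop:RH}]\label{thm:NAH}
For all $\chi,w$, there are equivalences
\[\Kt\big(\T_G^{\Dol}(\chi)_w\big)\simeq\Kt\big(\T_G^{\dR}(\chi)_w\big)\simeq\Kt\big(\T_G^{\Bet}(\chi)_w\big).\]
\end{thm}

For the Borel--Moore homology of the stacks, such comparisons are proved in \cite{Hen}, building on work of Simpson \cite{Sim}. A K-theoretic comparison of the Dolbeault and de Rham stacks is anticipated in the introduction of \cite{PTc}.

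\begin{cor}\label{cor:gcd}
The spectrum $\Kt(\T^\star_{\GL(r)}(\chi)_w)$ depends only on $g$, $r$ and $\gcd(r,\chi,w)$. If this gcd is one, it is the complex K-theory of the smooth moduli space of Higgs bundles of rank $r$ and Euler characteristic one.
\end{cor}

\subsection{The role of twisted Higgs bundles}
We express $\Kt$ as vanishing cycles on a smooth stack, and give a criterion for these to be constant in a family. Applied to $\lambda$-connections, the criterion gives the first equivalence of Theorem~\ref{thm:NAH}. Applied to a deformation to the normal cone, it replaces Higgs bundles by $L$-twisted ones with $\deg L\gg0$. This is an integral form of the method of \cite{MS1,KK,PT}. The rest of the proof has three steps.

First, the Poincar\'e sheaf gives an equivalence of $L$-twisted quasi-BPS categories over the nodal spectral curves. The analogous result for $L=\Omega_C$ is due to Toda \cite{To}. We borrow his idea of combining weight estimates with a perturbation of stability.

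Second, we use an argument of Groechenig--Shen \cite{GS}: by support theorems, an extension of such an equivalence is invertible on invariants which are torsion free. We apply it after fixing the characteristic polynomial of the Higgs field at one point, where we can prove torsion freeness.

Third, the SL/PGL map is the fibre of a map of local systems of spectra on the Jacobian, as in \cite[Section~6]{GS}. A Nakayama argument, applied to the cone of this map, reduces the problem to moduli spaces of GL type.

\subsection{Complements}
The Betti case of Theorem~\ref{thm:main} cannot be lifted to categories. Indeed, let $\chi$ and $w$ be prime to $r$. The centre of $\T^{\Bet}_{\SL(r)}(\chi)_w$ is the coordinate ring of a smooth affine variety. The centre of $\T^{\Bet}_{\PGL(r)}(w)_{-\chi}$ is the ring of invariants for a faithful, symplectic, non-free action of a finite group on such a variety, so it is singular.

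We do not prove the categorical conjecture in the Dolbeault case, and our equivalences depend on choices. We also do not claim that the groups in Theorem~\ref{thm:main} are torsion free. In particular, the torsion freeness statements of \cite{GS,PT} are not used.

\subsection{Notation and convention}
We fix a point $o\in C$. Line bundles in $J=\Pic^0(C)$ are rigidified at $o$, so $J$ acts on moduli stacks by tensor product. We write $[n]$ for multiplication by $n$ on $J$, and $J[n]$ for its kernel. All functors are derived, and $\Gamma_Z$ denotes sections with support in $Z$. Singular cohomology of a quotient stack is that of its Borel construction.

\section{Quasi-BPS categories and topological K-theory}
In this section, we define the categories and express their topological K-theory by vanishing cycles.

\subsection{Windows and framed moduli spaces}
Consider a stack $\X=R/\GL(r)$, where $R$ is a smooth variety with a quasi-projective good quotient $N$. Let $F_o$ be the tautological bundle of rank $r$. By Luna's theorem, $\X\to N$ is \'etale locally at $y\in N$ of the form $V/H\to V/\!\!/H$, where $H$ is the stabilizer of the closed orbit over $y$. We call $\X$ \emph{of quiver type} if, in each such chart,
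\begin{itemize}
\item $H$ is a product of general linear groups, and $F_o$ is a sum of standard representations;
\item $V$ is, up to trivial summands, the representation space of a symmetric quiver.
\end{itemize}

The following stacks are of quiver type, because their Euler forms are symmetric and their $\Ext^2$ groups vanish:
\begin{itemize}
\item the stack $\M^L$ of semistable pairs $(F,\theta\colon F\to F\otimes L)$, for $\deg L>2g-2$;
\item the stack of semistable $\lambda$-connections with a logarithmic pole at $o$;
\item the stack $\GL(r)^{2g}/\GL(r)$.
\end{itemize}
The property is preserved by fixing determinants, by passing to the total space of a sum of bundles $\End(F_x)$, and by passing to the zero locus of a transversal section of such a sum.

For $\nu\colon B\C^*\to\X$, put $n_\nu=\wt\det(\nu^*\mathbb L_\X)^{>0}$. The \emph{window} $\W=\W(\X)_w\subset D^b(\X)$ consists of the objects $\mathcal A$ with
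\begin{equation}\label{eq:window}
\wt(\nu^*\mathcal A)\subset\Big[-\frac{n_\nu}2,\frac{n_\nu}2\Big]+\frac wr\wt(\nu^*\det F_o)\quad\text{for all }\nu.
\end{equation}
For $\X=\M^L$, it is the $L$-twisted quasi-BPS category of \cite[Definition~2.3]{PT}.

The \emph{framed space} is $Y=(R\times\C^r)^{\rm ss}/\GL(r)$, with semistability taken relative to $N$ for the determinant character. In a chart, this means that the framing vector generates the quiver representation. The variety $Y$ is smooth, and $\rho\colon Y\to N$ is projective.

When $J[r]$ acts on $R$, we use the same letters $\X,Y,N$ for the quotients by $J[r]$, the first two being stack quotients. All of Sections~2 and~3 applies to them, with $H$ replaced by a finite extension.

\begin{lemma}\label{lem:adm}
The window is a $\Perf(N)$-linear admissible subcategory of $D^b(\X)$ and, by pull-back, of $D^b(Y)$. The same holds equivariantly for a $\C^*$-action on $R$ commuting with $\GL(r)$.
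\end{lemma}
\begin{proof}
On a chart, $\W$ is generated by $\mathcal U=\bigoplus\tau\otimes\cO$, where $\tau$ runs over the finitely many irreducible representations of $H$ satisfying \eqref{eq:window} at the origin \cite[Lemma~3.5]{PTa}. The algebra $\End(\mathcal U)$ has finite global dimension \cite[Theorem~1.6.1]{SVdB}. Both facts pass to finite extensions of $H$.

We recall the quantization theorem \cite[Theorem~3.29]{HL}. Let an unstable stratum have cocharacter $\lambda$, normalized so that its normal bundle has positive weights, with sum $\eta_\lambda$. Then removing the stratum does not change the cohomology of a complex whose $\lambda$-weights are $>-\eta_\lambda$. For the complement of $Y$ in the total space of $F_o$, the framing contributes to each normal bundle, so $\eta_\lambda>n_\lambda$. Hence pull-back to $Y$ is fully faithful on $\W$.

On both $\X$ and $Y$, the functor $\Hom(\mathcal U,-)$ takes values in bounded complexes of finitely generated $\End(\mathcal U)$-modules. These are perfect, so we obtain right adjoints of the inclusions. They commute with \'etale base change, and therefore glue. Left adjoints are obtained by duality, which exchanges $w$ and $-w$. Adjoints of equivariant functors are equivariant.
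\end{proof}

\subsection{Quasi-BPS categories}
Let $\X$ be of quiver type. Let $\V\to\X$ be a sum of bundles $\End(F_x)$, or of their traceless parts. For a section $s$ with derived zero locus $j\colon s^{-1}(0)\to\X$, put
\[\T(s)_w=\{\mathcal A\in D^b(s^{-1}(0)) : \text{the pull-back of $j_*\mathcal A$ to $\V$ lies in }\W(\V)_w\}.\]

\begin{defn}\label{def:T}
Put $d=\chi+r(g-1)$ and $\zeta=e^{2\pi id/r}$. For $G=\GL(r)$, we define $\M^\star_G(\chi)=s^{-1}(0)$ and $\T^\star_G(\chi)_w=\T(s)_w$, with $\V=\End(F_o)$ and the following data.
\begin{itemize}
\item[(Dol)] $\X=\M^{\Omega_C(o)}$ in degree $d$, and $s=\Res_o\theta$.
\item[(dR)] $\X$ is the stack of semistable connections of degree $d$ with a logarithmic pole at $o$, and $s=\Res_o\nabla+d/r$.
\item[(Bet)] $\X=\GL(r)^{2g}/\GL(r)$, and $s=\zeta^{-1}\prod[A_i,B_i]-1$.
\end{itemize}
For $G=\SL(r)$, we require the determinant to be, respectively, $\cO_C(d\,o)$ with zero Higgs field, the same bundle with its tautological connection, or the trivial local system. We replace $\V$ and $s$ by their traceless parts. In the Betti case, we first remove the locus where $\frac1r\tr(\zeta^{-1}\prod[A_i,B_i])$ is a nontrivial $r$th root of unity. For $G=\PGL(r)$, we divide the $\SL(r)$ data by $J[r]$.
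\end{defn}

The scalar automorphisms $\C^*$ are kept for all three groups, and $w$ is the weight with respect to them. For $\star=\Dol$, these are the categories of \cite[Definition~2.5 and Section~7]{PT}.

\subsection{Relative topological K-theory}\label{sub:K}
For a $\Perf(S)$-linear category $\mathcal C$, Moulinos \cite{Mou} defines a sheaf of $KU$-modules $\K_S(\mathcal C)$ on $S^{\rm an}$, a relative version of Blanc's $\Kt$ \cite{Bl}. We use the following facts; see \cite{HLP}, \cite[Theorem~2.12, Proposition~2.25]{GS} and \cite[Section~3]{PT}.
\begin{itemize}
\item The functor $\Kt$ is localizing and $\A^1$-invariant, and it satisfies d\'evissage for coherent sheaves.
\item The functor $\K_S$ commutes with \'etale base change and proper push-forward. It takes linear semiorthogonal decompositions to direct sums.
\item Let $Y$ be the quotient of a smooth quasi-projective variety by a finite abelian group. Then $\K(D^b(Y))$, on the coarse space, is the sheaf $\KU_Y$ of equivariant complex K-theory, and its global sections are $\Kt(D^b(Y))$.
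\end{itemize}
By Lemma~\ref{lem:adm}, $\K_N(\W)$ is a direct summand of $\rho_*\KU_Y$. So a natural comparison map which is an equivalence for $D^b(Y)$ is an equivalence for $\W$. For example, $\Kt(\W)=\Gamma(N,\K_N(\W))$, and $\K_N(\W)$ commutes with restriction to the fibres of a smooth map from $\X$ to a variety.

These sheaves are constructible with perfect stalks. The operations used below preserve such sheaves and commute with extension of scalars on them.

\begin{lemma}\label{lem:stalk}
The stalk $\K_N(\W)_y$ has no odd homotopy. Its $\pi_0$ is the subgroup of $KU^0(\rho^{-1}(y))$ spanned by the bundles $\tau\otimes\cO$ in the proof of Lemma~\ref{lem:adm}.
\end{lemma}
\begin{proof}
We may assume that $\X=V/H$ and $y=0$. Since scaling contracts $V/\!\!/H$ to the origin, the stalk is $\Kt(\W)=\Kt(\End\,\mathcal U)$. The algebra $\End\,\mathcal U$ is nonnegatively graded, with degree zero part $\prod_\tau\C$. The claim follows from $\A^1$-invariance.
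\end{proof}

\subsection{Vanishing cycles and dimensional reduction}
For a function $f$ and a sheaf $\F$, let $\varphi_f\F=(\Gamma_{\{\re f\leq0\}}\F)|_{f^{-1}(0)}$. This functor commutes with proper push-forward. For a function $f$ on a stack of quiver type, put
\[\sV(\X,f)=\Gamma\big(\varphi_f\K_N(\W(\X)_w)\big).\]

A \emph{gauge} on a variety $S$ with a $\C^*$-action is a proper continuous function $\varrho\colon S\to\mathbb R_{\geq0}$ with $\varrho(zx)=|z|\varrho(x)$. If $\F$ is locally constant along the $\mathbb R_{>0}$-orbits, its sections over $\{\varrho<\eps\}$ do not depend on $\eps\in(0,\infty]$. Hence
\begin{equation}\label{eq:contract}
\Gamma(S,\F)\simeq\Gamma(\varrho^{-1}(0),\F).
\end{equation}
Likewise, the sections of such a sheaf over a relative cone are its sections over the vertex.

The next proposition is an integral version of a comparison in \cite{PTd}.

\begin{prop}\label{prop:koszul}
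Let $f(x,v)=\tr(s(x)v)$ on $\V$. Then $\Kt(\T(s)_w)\simeq\sV(\V,f)$.
\end{prop}
\begin{proof}
Let $\C^*$ scale the fibres of $\V$, and let $q$ be the corresponding character. Write $\W=\W(\V)_w$, and let $\mathcal C\subset D^b(\V/\C^*)$ be the graded window. Let $i\colon\V_0\to\V$ be the derived zero fibre of $f$. By base change, $\mathcal C$ induces semiorthogonal components
\[\mathcal C_0^{\rm perf}\subset\Perf(\V_0/\C^*),\qquad \mathcal C_0\subset D^b(\V_0/\C^*),\qquad \W_1\subset D^b(f^{-1}(1)).\]
Koszul duality identifies $\T(s)_w$ with the graded matrix factorizations of $f$ in $\mathcal C$; see \cite[Lemma~2.6, Corollary~3.15]{PTb} and \cite[(6.4)]{PT}. The latter category is the quotient $\mathcal C_0/\mathcal C_0^{\rm perf}$.

The following statements hold for the ambient categories, and hence for these components.
\begin{enumerate}
\item The map $i^*\colon\Kt(\mathcal C)\to\Kt(\mathcal C_0^{\rm perf})$ is an equivalence, because scaling retracts both $\V$ and $\V_0$ onto $\X$. Moreover $i_*i^*=1-q$.
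\item By d\'evissage, $\Kt(\mathcal C_0)\to\Kt(\mathcal C)\to\Kt(\W_1)$ is a fibre sequence.
\item Forgetting the grading gives a split surjection $\Kt(\mathcal C)\to\Kt(\W)$. Any section identifies $\Kt(\W)$ with the cofibre of $1-q$. This is because $\Kt(\V/\C^*)=\Kt(\X)[q^{\pm1}]$.
\end{enumerate}
By the octahedral axiom, $\Kt(\T(s)_w)$ is the fibre of the restriction $\Kt(\W)\to\Kt(\W_1)$.

Let $N$ be the good moduli space of $\V$. As $f$ has weight one, $\Kt(\W_1)$ is the spectrum of sections of $\K_N(\W)$ over $\{\re f>0\}$. So the fibre consists of the global sections of $\Gamma_{\{\re f\leq0\}}\K_N(\W)$. Both these and $\sV(\V,f)$ equal the sections of that sheaf over the vertex of the cone $N$.
\end{proof}

\begin{remark}\label{rmk:trace}
An affine space factor of $\V$ on which $f$ does not depend has no effect on $\sV(\V,f)$. For $\star=\Dol,\dR$, the section $s$ is traceless by the residue theorem, so the scalar part of $v$ is such a factor. Thus the reduced categories of \cite{PT} have the same $\Kt$ as the unreduced ones.

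The space $H^0(\Omega_C)$ of scalar one-forms is another such factor. So for $\SL(r)$ and $\PGL(r)$ we may fix only the line bundle $\det F$, and impose no trace conditions. We do so everywhere below, except in Subsection~\ref{sub:RH}.
\end{remark}

\section{Nonabelian Hodge theory for quasi-BPS categories}
In this section, we prove Theorem~\ref{thm:NAH}. The same method then relates Higgs bundles to twisted Higgs bundles.

\subsection{Deformations of the potential}
\begin{lemma}\label{lem:deform}
Let $\X$ be of quiver type, with a $\C^*$-action. Let $f,t$ be homogeneous functions of positive weight, with $t\colon\X\to\A^1$ smooth. Let $\mathcal Z\subset\X$ be the critical scheme of $f$ relative to $t$, and let $Z\subset N$ be its image. Assume that
\begin{enumerate}
\item[(a)] $df$ vanishes on the scheme $\mathcal Z$;
\item[(b)] $Z$ has a gauge $\varrho$.
\end{enumerate}
Then $\sV(\X_0,f)\simeq\sV(\X_1,f)$, where $\X_c=t^{-1}(c)$.
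\end{lemma}
\begin{proof}
We show that the restrictions $\sV(\X,f)\to\sV(\X_c,f)$ are equivalences for $c=0,1$. We may replace $\W$ by $D^b(Y)$.

By (a), near each point of $Y$ there is a holomorphic vector field $\partial$ with $\partial t=1$ and $\partial f=0$. We can average it over the finite stabilizer. Its flow identifies $(Y,f)$ locally with the product of a fibre $(Y_c,f)$ and a disc. Put $\F=\rho_*\varphi_f\KU_Y$, a sheaf supported on $Z$. By the local product structure and properness of $\rho$, the formation of $\F$ commutes with restriction to the fibres of $t$, and $\varphi_t\F=0$. By homogeneity, $\F$ is locally constant along the $\C^*$-orbits.

The compact invariant set $\varrho^{-1}(0)$ lies in $Z_0$. So \eqref{eq:contract} gives $\Gamma(Z,\F)\simeq\Gamma(Z_0,\F)$. It also identifies the fibre of
\[\Gamma(Z,\F)\longrightarrow\Gamma(\{\re t>0\},\F)\simeq\Gamma(Z_1,\F)\]
with $\Gamma(\varrho^{-1}(0),\varphi_t\F)$, which is zero.
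\end{proof}

In both applications, it suffices to check (a) and (b) for $\GL(r)$. Indeed, tensoring with rank one objects gives a smooth map, compatible with $f$ and $t$, from the fixed determinant family times a smooth factor to the $\GL(r)$ family. Moreover, a gauge restricts to closed invariant subsets and can be averaged over $J[r]$.

\subsection{Higgs bundles and connections}
\begin{prop}\label{prop:hod}
We have $\Kt(\T_G^{\Dol}(\chi)_w)\simeq\Kt(\T_G^{\dR}(\chi)_w)$.
\end{prop}
\begin{proof}
Let $\X\to\A^1$ be the stack of semistable $t$-connections $\nabla\colon F\to F\otimes\Omega_C(o)$ of degree $d$. It is smooth over $\A^1$: the obstruction space is dual to the endomorphisms of $(F,\nabla)$ vanishing at $o$, and these are zero by semistability. Put $s=\Res_o\nabla+td/r$, and consider $f=\tr(sv)$ on $\V=\End(F_o)$. Give $t,\nabla,v$ weight one. By Proposition~\ref{prop:koszul}, it suffices to check the hypotheses of Lemma~\ref{lem:deform} for $\V$.

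\emph{Condition (a).} Consider a point of $\mathcal Z$ with values in an Artin ring. Then $s=0$, and $v$ annihilates the relative derivative of $s$. The cokernel of this derivative is
\[\mathbb H^2\big(\cEnd F\xrightarrow{\nabla}\cEnd F\otimes\Omega_C\big).\]
By Serre duality, $v=u_o$ for an endomorphism $u$ of $(F,\nabla)$.

The remaining component of $df$ is the pairing of $u$ with the obstruction to moving $t$ while keeping $s=0$. Local solutions are $\nabla+\eps\nabla_i$, where the $\nabla_i$ are local connections with residue $-d/r$ at $o$. So the obstruction is represented by the cocycle $\nabla_i-\nabla_j$. Up to sign, the pairing is
\begin{equation}\label{eq:at}
\int_C\tr(u\circ\mathrm{at}(F))-\frac dr\tr u=\tr\big(u\mid\Gamma(C,F)\big)-\frac\chi r\tr u,
\end{equation}
where $\mathrm{at}(F)$ is the Atiyah class.

The equality in \eqref{eq:at} is the holomorphic Lefschetz formula, which holds over any base. To see this, note that the endomorphism of $\Gamma(C,F)$ induced by $u$ is the boundary of $u$ for the sequence
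\[0\to F\boxtimes(F^\vee\otimes\Omega_C)\to F\boxtimes(F^\vee\otimes\Omega_C)(\Delta)\to\cEnd F\to0\]
on $C\times C$. Its trace is computed by pushing this extension to the diagonal, where it is given by $\mathrm{at}(F)-\frac12\mathrm{at}(\Omega_C)$.

The stabilizers of closed points of $\X$ act trivially on the line bundle $(\det\Gamma(C,F))^r\otimes(\det F_o)^{-\chi}$. Hence it descends to the good moduli space \cite[Theorem~10.3]{Alp}, and the automorphism $1+\eps u$ acts trivially on it. This says that \eqref{eq:at} vanishes.

\emph{Condition (b).} Let $M$ be the moduli space of $\{s=0\}\subset\X$. Its fixed locus is closed in the nilpotent cone, hence proper. Every orbit has a limit at $0$ by semistable reduction; see \cite[Section~10]{Sim} and \cite[Theorem~5.1]{Lan}. By \cite[Section~11]{Sim}, $M$ is compactified by adding the compact quotient $U/\C^*$, where $U$ is the set of points with no limit at $\infty$. A norm on the Seifert bundle $U\to U/\C^*$, extended by zero, is a gauge on $M$.

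Now $Z$ is a cone over $M$. A pair with nilpotent $u$ degenerates to one with $u=0$, along the filtration by the kernels of the powers of $u$. So the characteristic polynomial of $u$ defines a finite equivariant map $Z\to M\times\A^r$, and $Z$ has a gauge.
\end{proof}

\subsection{Connections and local systems}\label{sub:RH}
\begin{prop}\label{prop:RH}
We have $\Kt(\T_G^{\dR}(\chi)_w)\simeq\Kt(\T_G^{\Bet}(\chi)_w)$.
\end{prop}
\begin{proof}
Consider the logarithmic connections for which all eigenvalues of $s^{\dR}$ have small absolute value. They are semistable, since the residue theorem forces a saturated subconnection to have slope $d/r$. They are also non-resonant. So a coordinate at $o$ identifies $F_o$ with a nearby fibre of the local system, and the local monodromy is $\zeta\exp(-2\pi is^{\dR})$. The Riemann--Hilbert correspondence is then an equivariant biholomorphism between open subsets of the varieties $R$ presenting $\X^{\dR}$ and $\X^{\Bet}$. These open subsets are preimages of open subsets of the good quotients, and they contain the zero loci of $s$.

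We have $s^{\Bet}=\mathsf e(s^{\dR})$ for an equivariant holomorphic map $\mathsf e$ with $\mathsf e(0)=0$ and $d\mathsf e_0$ invertible. Write $\mathsf e(X)=a(X)X$, where $a(X)=\int_0^1d\mathsf e_{tX}\,dt$. The function $\det a$ is invariant, so it is non-zero when the eigenvalues of $X$ are small. Using the transpose of $a$ on the fibres, we obtain an analytic isomorphism between open parts of $\V^{\dR}$ and $\V^{\Bet}$. It preserves $f$, and the open parts contain the critical loci.

By the Hilbert--Mumford criterion, this isomorphism identifies the framed spaces. So there is a map
\[\K_N(\W^{\dR})\longrightarrow\rho_*\KU_Y\longrightarrow\K_N(\W^{\Bet})\]
over the corresponding open subset of $N$. We claim that it is an equivalence on stalks. In Lemma~\ref{lem:stalk}, the set of representations $\tau$ depends only on $H$, $V$ and $F_o$, which are analytic invariants. The topological type of $\tau\otimes\cO$ on $\rho^{-1}(y)$ does not depend on the chart, because scaling contracts the null cone of $V$ equivariantly to the origin. So the two stalks are the same subgroup of $KU^*(\rho^{-1}(y))$, which proves the claim. Now apply $\Gamma\varphi_f$ and Proposition~\ref{prop:koszul}.
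\end{proof}

\subsection{The comparison with twisted Higgs bundles}
Let $D\ni o$ be a reduced divisor of large degree, and put $L=\Omega_C(2D)$. Choose $\eta\in H^0(L)$ which vanishes nowhere on $D$. Let $B$ be the Hitchin base of $\M^L$, and write $\Res$ for the sum of the residues at the points of $D$. The function
\[f_L=\tfrac12\Res\big(\tr(\theta^2)/\eta\big)\]
factors through $B$. Let $\T^L_G(\chi)_w$ be the window of $\M^L$, of a fibre of $\det\colon\M^L\to\Pic(C)$, or of the quotient of this fibre by $J[r]$, according to $G$.

\begin{prop}\label{prop:twist}
We have $\Kt(\T_G^{\Dol}(\chi)_w)\simeq\Gamma\big(\varphi_{f_L}\K_B(\T^L_G(\chi)_w)\big)$. Moreover, at a critical point of $f_L$ on $\M^L$ we have $\theta=\eta u+\theta_0$, with $u\in\End(F)$ and $\theta_0\in H^0(\cEnd F\otimes\Omega_C)$.
\end{prop}
\begin{proof}
In Definition~\ref{def:T}(Dol), we may replace $o$ by $D$. Indeed, $\M^{\Omega_C(o)}\subset\M^{\Omega_C(D)}$ is cut out transversally by a section of the self-dual bundle $\mathcal N=\End(F|_{D-o})$. By the Koszul resolution, push-forward extends the range of $\nu$-weights by exactly $\wt\det(\nu^*\mathcal N)^{>0}$ at each end. The interval \eqref{eq:window} for $\V$ grows by the same amount.

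Let $\X$ be the stack of tuples $(F,\theta,v,t)$ with
\[(F,\theta)\in\M^L,\qquad v\in\End(F|_D),\qquad \theta|_D=t\eta v.\]
It is the deformation to the normal cone of $\M^{\Omega_C(D)}\subset\M^L$, so it is smooth over $\A^1$. For a lift $\tilde v\in\End(F|_{2D})$ of $v$, put
\begin{equation}\label{eq:ft}
f=\Res\tr\big(\theta\tilde v-\tfrac t2\,\eta\tilde v^2\big).
\end{equation}
This does not depend on the lift. At $t=0$ it is the function of Proposition~\ref{prop:koszul}, and at $t=1$ it is $f_L$. Give $\theta,v,t$ the weights $2,1,1$. We check the hypotheses of Lemma~\ref{lem:deform}.

Regard \eqref{eq:ft} as a function of unconstrained tuples $(F,\theta,\tilde v,t)$. The choice of lift is a Lagrange multiplier for the equation $\theta|_D=t\eta v$. So this changes neither the absolute nor the relative critical scheme. Varying $\tilde v$ gives $\theta|_{2D}=t\eta\tilde v$. Next, vary $(F,\theta)$ with $F|_{2D}$ trivialized. The derivative of $\theta|_{2D}$ has cokernel
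\[\mathbb H^2\big(\cEnd F(-2D)\xrightarrow{[\theta,-]}\cEnd F\otimes\Omega_C\big).\]
By Serre duality, $\tilde v=u|_{2D}$ for an endomorphism $u$ of $(F,\theta)$, over any base. At $t=1$, this gives the second assertion.

Since $\tr(u^2)$ is constant along $C$, the residue theorem gives $\partial_tf=-\frac12\Res(\eta\tr u^2)=0$. This is (a). As in Proposition~\ref{prop:hod}, the Hitchin map, the characteristic polynomial of $u$ and the function $t$ define a proper equivariant map $Z\to B\times\A^r\times\A^1$. This gives (b).
\end{proof}

\section{Duality over the nodal spectral curves}
In this section, we prove the $L$-twisted categorical duality over the open subset $B^\circ\subset B$ of nodal spectral curves.

Since $\deg L$ is even, $r$ divides $\chi(\cO_\Sigma)$ for a spectral curve $\Sigma$. Tensoring with $\cO_C(o)$ changes Euler characteristics by $r$. So we may let $\M$ and $\M'$ be the stacks $\M^L$ whose spectral sheaves have \emph{degree} $\chi$ and $w$ respectively. We put
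\[\T=\W(\M)_w,\qquad \T'=\W(\M')_{-\chi}.\]
Both are admissible in derived categories of smooth varieties projective over $B$. Hence a linear functor between them has a linear right adjoint, whose formation commutes with \'etale base change on $B$.

\subsection{Weights of the Poincar\'e sheaf}
Let $\cH\to B^\circ$ be the stack of all torsion-free sheaves of rank one on the spectral curves. The smoothing parameters $t_e$ of the nodes of $\Sigma$ are independent functions on $B^\circ$. Indeed, the obstruction lies in $H^1(\widetilde\Sigma,\Omega_{\widetilde\Sigma}\otimes L\otimes\Omega_C^{-1})=0$, where $\widetilde\Sigma$ is the normalization. Near a sheaf $E$, the map $\cH\to B^\circ$ is therefore given, up to a smooth factor, by equations $t_e=x_ey_e$, one for each node where $E$ is not free. Thus $\cH$ is smooth and $\cH\times_{B^\circ}\cH$ is normal.

The pairs of line bundles form an open subset of $\cH\times_{B^\circ}\cH$ whose complement has codimension at least two. Let $\cP$ be the reflexive extension of the Deligne pairing from this subset.

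Work over a small affine \'etale neighbourhood of a curve $\Sigma$, with a section through each irreducible component. Let $I$ be the set of components. Orient the nodes, so that each has a boundary $\partial e\in\Z^I$, and put
\[\sZ=\sum_e\big[-\tfrac12,\tfrac12\big]\,\partial e\subset\mathbb R^I.\]
A cocharacter $\lambda$ of $\mathrm{Aut}(E)$ is a vector in $\Z^I$, and $\langle\lambda,\sZ\rangle=[-n_\lambda/2,n_\lambda/2]$.

For $\psi\in\mathbb Q^I$ with integral sum, let $\cH_\psi$ be the open substack of sheaves of degree $\sum\psi_i$ such that
\[\chi(E_{\Sigma'})\geq\psi(\Sigma')-\tfrac12\deg\omega_\Sigma|_{\Sigma'}\]
for every subcurve $\Sigma'$. Here $E_{\Sigma'}$ is the torsion-free quotient on $\Sigma'$. A line bundle lies in $\cH_\psi$ exactly when its multidegree lies in $\psi+\sZ$.

\begin{lemma}\label{lem:weights}
The sheaf $\cP$ is maximal Cohen--Macaulay. Regard it as a perfect complex on $\cH\times\cH$. If $E'\in\cH_\psi$ and $\lambda$ is a cocharacter of $\mathrm{Aut}(E)$, then the $\lambda$-weights of its fibre at $(E',E)$ lie in $\langle\lambda,\psi+\sZ\rangle$. The same holds with the factors exchanged.
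\end{lemma}
\begin{proof}
Formally near $(E',E)$, the fibre product is a product of a smooth factor and of conifolds $x'_ey'_e=x_ey_e$. Its class group is freely generated by the ideals $(x_e,x'_e)$. At the generic point of the singular locus of one conifold, the spectral curve has a single node and is irreducible. There $\cP$ is Cohen--Macaulay by Arinkin's theorem \cite{Ar}, so its class has coefficient $0$ or $\pm1$. Hence $\cP$ is, up to a character, an exterior product of modules $\cO$, $(x_e,x'_e)$ and $(x_e,y'_e)$. In particular it is Cohen--Macaulay.

The equations of the fibre product in $\cH\times\cH$ have weight zero. On the ambient space, $(x,x')$ has a resolution $\cO^2\to\cO^2$, and both terms have the $\lambda$-weights of $x$ and $x'$. These are the weights of the line bundle $(x,x')$ on $\{y'\neq0\}$ and on $\{x'\neq0\}$. The ideal $(x,y')$ is treated in the same way.

So every weight at $(E',E)$ is the weight of $\cP$ at $(E'',E)$, for some line bundle $E''$ near $E'$ on the same curve. The latter weight is the pairing of $\lambda$ with the multidegree of $E''$. Finally, $E''\in\cH_\psi$ because $\cH_\psi$ is open.
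\end{proof}

\subsection{The equivalence}
\begin{prop}\label{prop:nodal}
The kernel $\cP$ induces an equivalence $\Phi\colon\T'|_{B^\circ}\to\T|_{B^\circ}$.
\end{prop}
\begin{proof}
The statement is \'etale local on $B^\circ$. Let $\W(\psi;\delta)\subset D^b(\cH_\psi)$ consist of the objects whose weights lie in $\langle\lambda,\delta+\sZ\rangle$ for all $\lambda$. Let $r_i$ be the degree of the $i$th component over $C$, and put $\psi_i=\chi r_i/r$ and $\psi'_i=wr_i/r$. Then
\[\T=\W(\psi;\psi'),\qquad \T'=\W(\psi';-\psi).\]
By Lemma~\ref{lem:weights}, $\Phi$ takes values in $\T$.

Let $\eps,\eps'\in\mathbb Q^I$ be small and generic, with sum zero. Then $\cH_{\psi+\eps}\subset\cH_\psi$ is a trivial $\C^*$-gerbe over a family of fine compactified Jacobians. The subcategory $\W(\psi;\delta+\eps)\subset\W(\psi;\delta)$ is admissible, as in Lemma~\ref{lem:adm}. We use three facts, for both $\psi$ and $\psi'$. They can be checked on charts, where the stabilizers are tori.
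\begin{enumerate}
\item A complex with weights in $\langle\lambda,2\sZ+\eps\rangle$ has the same cohomology on $\cH_\psi$ and on $\cH_{\psi+\eps}$. Indeed, a destabilizing quotient is supported on a subcurve $\Sigma'$ with $\eps(\Sigma')>0$. The normal bundle of a stratum has positive weights when $\lambda$ is larger on quotients than on subobjects. So $\langle\lambda,\eps\rangle>0$ and $\eta_\lambda=n_\lambda$, and the quantization theorem applies.
\item Restriction identifies $\W(\psi;\delta+\eps')$ with the category of complexes on $\cH_{\psi+\eps}$ of the given central weight. This is the magic window theorem \cite[Theorem~1.2]{HLS}, since the boundary of the perturbed window contains no lattice point.
\item An object of $\W(\psi;\delta)$ which is right orthogonal to all $\W(\psi;\delta+\eps)$ is zero. Indeed, on a chart the window is generated by the characters in a closed polytope. Each of them lies in some small generic translate of the polytope.
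\end{enumerate}

Put $\T'_\eps=\W(\psi';-\psi-\eps)$ and $\T_\eps=\W(\psi;\psi'-\eps)$. Let $\Phi_\eps$ be $\Phi$ followed by restriction to $\cH_{\psi+\eps}$.

Take $\mathcal B\in\T'_\eps$. In the first variable, $\cP\otimes\mathcal B$ has weights in $\langle\lambda,2\sZ-\eps\rangle$. By (1), $\Phi\mathcal B$ can be computed on $\cH_{\psi'-\eps}$. So $\Phi\mathcal B\in\T_\eps$ by Lemma~\ref{lem:weights}.

By \cite[Theorem~A]{MRV}, the Cohen--Macaulay Poincar\'e sheaf gives a derived equivalence between any two fine compactified Jacobians of a reduced curve with planar singularities. Equivalences can be tested on fibres, so this also holds in our family. Together with (2), this shows that $\Phi_\eps|_{\T'_\eps}$ is an equivalence and that $\Phi(\T'_\eps)=\T_\eps$.

For $E\in\cH_{\psi+\eps}$, let $\cP_E$ be the restriction of the perfect complex $\cP$ to $\cH_{\psi'}\times\{E\}$. The fibre of $\Phi_\eps\mathcal A$ at $E$ is $\Hom(\cP_E^\vee,\mathcal A)$, and $\cP_E^\vee\in\T'_\eps$ by Lemma~\ref{lem:weights}. So $\Phi_\eps$ kills the right orthogonal of $\T'_\eps$. Hence, for every $\mathcal A\in\T'$, the composite
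\[\Hom(\math{\mathcal B},\mathcal A)\to\Hom(\Phi\mathcal B,\Phi\mathcal A)\to\Hom(\Phi_\eps\mathcal B,\Phi_\eps\mathcal A)\]
is an isomorphism. The second arrow is an isomorphism by (1), so the first is too.

Let $\Psi$ be the right adjoint of $\Phi$. We have shown that the cone of $\mathcal A\to\Psi\Phi\mathcal A$ is right orthogonal to all $\T'_\eps$. By (3), $\Phi$ is fully faithful. Its image is right admissible and contains all $\T_\eps$, so it equals $\T$, again by (3).
\end{proof}

\section{Torsion freeness with fixed eigenvalues}
In this section, we prove the torsion freeness needed to pass from rational to integral coefficients.

Let $\ell$ be a prime and $n$ an integer prime to $\ell$. Let $\OO$ be the ring of integers of $\mathbb Q_\ell(\mu_n)$. We denote by $\kappa$ a rank one $\OO$-local system on $J$ with monodromy in $\mu_n$. It defines local systems on all components of $\Pic(C)$, and on moduli stacks by pull-back along the determinant.

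\subsection{Nilpotent endomorphisms}
Call a quotient stack with such a local system \emph{good} if each $H_i^{\rm BM}$ is free over $\OO$ and pure of weight $-i$. Here weights are defined on a finite cover trivializing the local system. For a smooth stack, possibly only locally of finite type, we ask instead that $H^i$ be free and pure of weight $i$.

Goodness is preserved by products and by torsors under vector bundle stacks. A stack with a finite stratification by good stacks is good, since the boundary maps vanish by purity and freeness.

Let $\mathcal Bun^{\leq a}$ be the stack of bundles of a given rank and degree whose Harder--Narasimhan slopes are at most $a$. Let $\mathcal Nil^{\leq a}$ be the stack of pairs $(F,u)$, with $F\in\mathcal Bun^{\leq a}$ and $u\in\End(F)$ nilpotent.

\begin{lemma}\label{lem:nil}
The stack $\mathcal Nil^{\leq a}$ is good for every $\kappa$.
\end{lemma}
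\begin{proof}
\emph{Step 1: the stack $\mathcal Coh$ of coherent sheaves of a given class on $C$ is good.} The variety $\mathrm{Sym}^mC$ is good for trivial $\kappa$ by \cite{Mac}. A nontrivial $\kappa$ is nontrivial over both the fraction field and the residue field of $\OO$. Over either field it is acyclic on $J$, and hence on $\mathrm{Sym}^mC$ for $m\gg0$. By the Lefschetz hyperplane theorem and duality, its cohomology on any $\mathrm{Sym}^mC$ is concentrated in degree $m$. So $\mathrm{Sym}^mC$ is good in all cases.

The Quot scheme of finite length quotients of a sum of line bundles is paved by affine bundles over products of symmetric powers, so it is good. These Quot schemes compute, in any given range of degrees, the cohomology of the stack of torsion sheaves and that of the stack of vector bundles \cite{BGL}. Finally, stratify $\mathcal Coh$ by the length of the torsion. The strata are vector bundle stacks over products of these two stacks, and their codimensions tend to infinity.

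\emph{Step 2: chains.} Let $\cQ$ be the stack of chains $F_k\subset\dots\subset F_1$ of coherent sheaves with given classes, with the local system pulled back by $\bigotimes\det F_i$. It is an iterated vector bundle stack over a product of stacks $\mathcal Coh$, so it is smooth and good. We claim that the open substack $\cQ^{\leq a}$ defined by $F_1\in\mathcal Bun^{\leq a}$ is good.

The Harder--Narasimhan filtration of $F_1$ induces a filtration of the chain. Stratify $\cQ$ by the classes of the graded pieces. The group $\Ext^2$ out of a chain of injections vanishes, because coherent sheaves on $C$ have no $\Ext^2$. So each stratum is smooth, and is an iterated vector bundle stack over the stack of graded pieces. Its normal bundle is filtered by the groups $\Ext^1$ between distinct pieces. On these, the torus scaling the pieces acts by primitive characters.

By \cite[Proposition~13.4]{AB}, the Euler classes of the normal bundles are not zero divisors over any field. So $H^*(\cQ)\to H^*(\cQ^{\leq a})$ is surjective over both the fraction field and the residue field of $\OO$. The first surjection gives purity. The second shows that every class over the residue field lifts to $\OO$, which gives freeness.

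\emph{Step 3: Jordan strata.} Following \cite{Sch}, stratify $\mathcal Nil^{\leq a}$ by the classes of $F_i=\ker u^i/\ker u^{i-1}$. The map $u$ induces injections $F_{i+1}\to F_i$. Hence $F$ has slopes $\leq a$ if and only if $F_1$ does.

Put $F'=F/F_1$, with induced endomorphism $u'$. Extensions of $(F',u')$ by $(F_1,0)$ are classified by the complex $\Hom([F'\xrightarrow{u'}F'],F_1)$. Those which induce a given injection $F_2\to F_1$ form a torsor under the vector bundle stack attached to $\Hom(\operatorname{coker}u',F_1)[1]$. By induction, each stratum is an iterated torsor of this kind over some $\cQ^{\leq a}$. So it is good.
\end{proof}

\subsection{Vanishing cycles on framed moduli spaces}
\begin{lemma}\label{lem:retract}
Let $h\colon Y\to S$ be a proper map from a smooth variety, and let $h'\colon\Y\to S$ be a map from a smooth quotient stack. Let $Y^\circ$ be open in both, with the same map $h^\circ$ to $S$. For a local system $\kappa$ pulled back from $S$, the restriction $h_*\kappa\to h^\circ_*\kappa$ factors through the restriction $h'_*\kappa\to h_*^\circ\kappa$.
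\end{lemma}
\begin{proof}
Resolve the singularities of the closure of $Y^\circ$ in $Y\times_S\Y$. Let $p$ and $p'$ be the projections to $Y$ and $\Y$. Then $p'$ is proper, and it is an isomorphism over $Y^\circ$. The required map is $p'_*p^*$.
\end{proof}

Let $Y$ be the framed space of $\M^L$, with Hitchin map $h\colon Y\to B$. Let $c\colon B\to\A^r$ be the characteristic polynomial of $\theta_o/\eta_o$. For $z\in\A^r$ and a sheaf $\F$ on $B$, put
\[\sV_z(\F)=\Gamma_{c^{-1}(z)}(\varphi_{f_L}\F).\]
This is the costalk of $c_*\varphi_{f_L}\F$ at $z$.

\begin{prop}\label{prop:free}
If $\deg D$ is large in terms of $g$ and the rank, then $\sV_z(h_*\kappa)$ has torsion free cohomology for all $z$ and $\kappa$.
\end{prop}
\begin{proof}
At a critical point of $f_L$, we have $\theta=\eta u+\theta_0$ as in Proposition~\ref{prop:twist}. Every step of the Harder--Narasimhan filtration of $F$ is preserved by $u$. It is also preserved by $\theta_0$ if the slope drops there by more than $2g-2$. Semistability of $(F,\theta)$ therefore gives $F\in\mathcal Bun^{\leq a}$, with $a=\deg F/r+(r-1)(2g-2)$.

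Take $D$ so large that $H^1(\cEnd F\otimes\Omega_C(D))=0$ on $\mathcal Bun^{\leq a}$. Let $\Y$ be the vector bundle over $\mathcal Bun^{\leq a}$ with fibre $H^0(\cEnd F\otimes L)\oplus F_o$. The open subset $Y^\circ=Y\cap\Y$ contains the critical locus of $f_L$ on $Y$. Apply Lemma~\ref{lem:retract} over $B\times\Pic(C)$, and write $\varphi=\varphi_{f_L}$. We obtain maps on $B$
\[h_*\varphi\kappa=\varphi h_*\kappa\to\varphi h'_*\kappa\to h'_*\varphi\kappa\to h^\circ_*\varphi\kappa=h_*\varphi\kappa,\]
whose composite is the identity. So it suffices to treat $\varphi\kappa$ on $\Y$.

Let $\mathcal S$ be the stack of pairs $(F,v)$, with $F\in\mathcal Bun^{\leq a}$ and $v\in\End(F|_D)$. The formula $v=(\theta/\eta)|_D$ makes $\Y$ an affine bundle over $\mathcal S$. For $\sigma\in H^0(\cEnd F\otimes\Omega_C(D))$, we have
\[f_L(\theta+\sigma)=f_L(\theta)+\Res\tr(v\sigma).\]
By Serre duality, the zero scheme of the linear part is the stack $\mathcal E\subset\mathcal S$ of pairs $(F,u)$ with $u\in\End(F)$. On $\mathcal E$ we have $f_L(\eta u)=0$, by the residue theorem. So, locally on $\mathcal S$, we can choose an origin for which $f_L$ is fibrewise linear.

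Now $\{\re f_L>0\}$ is a bundle of half-spaces over $\mathcal S\setminus\mathcal E$. Contracting the fibres shows that the direct image of $\varphi\kappa$ on $\mathcal S$ is $\Gamma_{\mathcal E}\kappa$. This is the dimensional reduction of \cite[Theorem~A.1]{Dav}.

Hence the cohomology of $\sV_z(h_*\kappa)$ is a direct summand of the Borel--Moore homology of the locus in $\mathcal E$ where $u$ has characteristic polynomial $z$. By the decomposition into generalized eigenspaces, this locus is a finite disjoint union of products of stacks $\mathcal Nil^{\leq a}$. We conclude by Lemma~\ref{lem:nil}.
\end{proof}

Let $\gamma\in J$ have order $m$, and let $\widetilde C\to C$ be the associated cyclic \'etale cover. The fixed locus $Y^\gamma$ is empty unless $m$ divides $r$. In that case, it is the framed space of rank $r/m$ for $\widetilde C$ and the pull-back of $L$ \cite[Lemma~8.9]{PT}. The function $f_L$ restricts to the function defined by the pull-backs of $D$ and $\eta$. On the critical locus, $c$ is the $m$th power of its counterpart for $\widetilde C$.

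We fix $D$ such that $\deg L>2g$ and Proposition~\ref{prop:free} applies to these finitely many covers. Identify the target of $\det$ with $J$, and put $Y_n=Y\times_{J,[n]}J$.

\begin{cor}\label{cor:free}
Let $\mathcal C$ be $D^b(Y_n)$ or $D^b(Y/J[n])$, with $\ell\nmid n$. Then the homotopy groups of $\sV_z(\K_B(\mathcal C))$ have no $\ell$-torsion.
\end{cor}
\begin{proof}
The direct image of the constant sheaf $\OO$ from $Y_n$ to $Y$ is $\bigoplus\kappa$. For $Y/J[n]$, the Atiyah--Segal character map \cite{AS} gives an equivalence on the coarse space
\begin{equation}\label{eq:AS}
\KU_{Y/J[n]}\otimes\OO\simeq\Big(\bigoplus_{\gamma\in J[n]}\KU_{Y^\gamma}\otimes\OO\Big)^{J[n]}.
\end{equation}
Indeed, on stalks it is the character table of a subgroup of $J[n]$, which is invertible over $\OO$. The invariants in \eqref{eq:AS} are a direct summand.

So it suffices to consider the Atiyah--Hirzebruch spectral sequences for $\sV_z$ on $Y_n$ and on the $Y^\gamma$. By Proposition~\ref{prop:free}, their second pages have no $\ell$-torsion. They degenerate rationally, hence also after localization at $\ell$, and the claim follows.
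\end{proof}

\section{Duality of integral topological K-theories}
In this section, we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:gcd}.

\subsection{Supports}
The second half of the next proof follows \cite[Lemma~3.3]{GS}.

\begin{lemma}\label{lem:nilpotent}
Let $\F$ be a direct summand of $\K_B(D^b(Y_n))$ or of $\K_B(D^b(Y/J[n]))$. A $KU$-linear endomorphism of $\F$ which vanishes over $B^\circ$ is nilpotent on $\F\otimes\C$.
\end{lemma}
\begin{proof}
Let $\beta$ be the Bott element. By \eqref{eq:AS}, $\F\otimes\C$ is a summand of a sum of complexes $(h_*\kappa)[\beta^{\pm1}]$ and $(h_*\C_{Y^\gamma})[\beta^{\pm1}]$. Here $\kappa$ now has complex coefficients. These complexes are semisimple by the decomposition theorem. We claim that all their supports meet $B^\circ$.

By Lemma~\ref{lem:retract}, $\rho_*\C_Y$ is a summand of the direct image of $\C$ from $\M^L$ to its good moduli space. We apply cohomological integrality \cite{Mei}, \cite[Theorem~4.6]{KK}. It says that each simple constituent of this direct image is a summand of the image of some $\mathrm{IC}_{M_1}\boxtimes\dots\boxtimes\mathrm{IC}_{M_k}$ under the direct sum map. Here the $M_i$ are moduli spaces of semistable $L$-twisted Higgs bundles of the same slope, with ranks $r_i$ summing to $r$.

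Let $\kappa$ have order $m$, and let $\widetilde C$ be the corresponding cover. Pull back to the product of the $\SL(r_i)$ moduli space with $J\times H^0(L)$. This shows that the direct image of $\mathrm{IC}_{M_i}\otimes\kappa$ on the Hitchin base vanishes unless $m\mid r_i$. If $m\mid r_i$, its only support is the image of the rank $r_i/m$ Hitchin base of $\widetilde C$. This is \cite[Theorem~0.4]{MS2} for $m=1$, and \cite[Theorem~0.1, Proposition~3.1]{MS3} in general. The case $m=1$ also applies to $Y^\gamma$, on its own curve.

The addition and push-forward maps between Hitchin bases are finite. So every support consists of the images of the curves $\Sigma_1\cup\dots\cup\Sigma_k$, where the $\Sigma_i$ are arbitrary spectral curves of fixed ranks over a cyclic \'etale cover of $C$. Since $\deg L>2g$, the coefficients of their equations have arbitrary and independent $1$-jets at all points of a fibre of the cover. At a given point of $\mathrm{Tot}(L)$, it is thus a condition of codimension at least three that a branch is singular, that two branches are tangent, or that three branches meet. So the general image is nodal, which proves the claim.

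We have shown that $\F\otimes\C$ is a summand of $(P\oplus Q[1])[\beta^{\pm1}]$, where $P$ and $Q$ are semisimple perverse sheaves whose supports meet $B^\circ$. The algebra of $\C[\beta^{\pm1}]$-linear endomorphisms of this complex is graded by the degree of $\Ext$, in finitely many nonnegative degrees. Its degree zero part injects under restriction to $B^\circ$. So the given endomorphism has positive degree, and is nilpotent.
\end{proof}

\subsection{Linearity over the Jacobian}
Normalize $\det\colon\M\to J$ so that it sends a line bundle $E$ on a spectral curve to $\mathrm{Nm}(E)(-\chi\,o)$. This makes $\T$ linear over $B\times J$.

The map $\M'\to\M'/J$ is a $J$-torsor. It defines a gerbe $\alpha$ on $(\M'/J)\times J$. Its twisted sheaves are the sheaves on $\M'\times J$ which are equivariant up to the Poincar\'e bundle of $J$. Mukai's equivalence, relative to $\M'/J$, gives
\begin{equation}\label{eq:mukai}
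D^b(\M'/J[n])\simeq D^b\big((\M'/J)\times J,[n]^*\alpha\big)
\end{equation}
for every $n\geq1$, compatibly with pull-back to the framed spaces; see \cite[Lemma~6.12]{GS}. These equivalences are linear over $\M'/J$, so they preserve the weight conditions. The case $n=1$ makes $\T'$ linear over $B\times J$.

Let $\T_n$ and $\T'_n$ be the base changes of $\T$ and $\T'$ along $[n]$. If $Y$ and $Y'$ are the framed spaces of $\M$ and $\M'$, then these are semiorthogonal components of $D^b(Y_n)$ and $D^b(Y'/J[n])$. The fibres of $\T$ and $\T'$ over $0\in J$ are $\T^L_{\SL(r)}(\chi)_w$ and $\T^L_{\PGL(r)}(w)_{-\chi}$.

For $\mathcal L\in J$, the Deligne pairing satisfies
\[\langle E'\otimes\mathcal L,E\rangle\cong\langle E',E\rangle\otimes\langle\mathcal L,\mathrm{Nm}\,E\rangle.\]
By reflexivity, this structure extends to $\cP$. So $\cP$ descends to an $\alpha^{-1}$-twisted coherent sheaf on $(\M'/J)\times_{B^\circ}\M$. Extend it to a twisted coherent sheaf over $B$, and compose the integral functor with the projection onto $\T$. We obtain a $\Perf(B\times J)$-linear functor
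\[\Phi\colon\T'\longrightarrow\T,\]
which is the equivalence of Proposition~\ref{prop:nodal} over $B^\circ$. Let $\Psi$ be its right adjoint.

\begin{prop}\label{prop:n}
If $\ell\nmid n$, then $\Phi\colon\sV_z(\K_B(\T'_n))\to\sV_z(\K_B(\T_n))$ is an equivalence after localization at $\ell$.
\end{prop}
\begin{proof}
The endomorphisms $\Psi\Phi-1$ of $\K_B(\T'_n)$ and $\Phi\Psi-1$ of $\K_B(\T_n)$ vanish over $B^\circ$. By Lemma~\ref{lem:nilpotent}, they act nilpotently on the rational homotopy groups of $\sV_z$. By Corollary~\ref{cor:free}, they act nilpotently on the $\ell$-local ones. So $\Psi\Phi$ and $\Phi\Psi$ are invertible there.
\end{proof}

\subsection{Proof of the main theorem}
Put $\Pi=\pi_1(J)\cong\Z^{2g}$.

\begin{lemma}\label{lem:nakayama}
Let $X$ be a $KU$-module with finitely generated homotopy groups and an action of $\Pi$. Suppose that $X^{h(n\Pi)}/\ell=0$ for every prime $\ell$ and every $n$ prime to $\ell$. Then $X=0$.
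\end{lemma}
\begin{proof}
Otherwise $X/\ell\neq0$ for some $\ell$. Its homotopy groups are finite $\ell$-groups, periodic of period two. Choose $n$ prime to $\ell$ such that $n\Pi$ acts on them through an $\ell$-group, and hence unipotently. For a basis element $\sigma$ of $n\Pi$, the map $\sigma-1$ is not an equivalence of $X/\ell$. Its fibre is therefore non-zero, and the other basis elements act unipotently on its homotopy groups. Iterating, we find $(X/\ell)^{h(n\Pi)}\neq0$, a contradiction.
\end{proof}

\begin{thm}\label{thm:dual}
For all $G,\chi,w$ and all $\star,\star'$, we have
\[\Kt\big(\T^{\star'}_{\check G}(w)_{-\chi}\big)\simeq\Kt\big(\T^\star_G(\chi)_w\big).\]
\end{thm}
\begin{proof}
By Theorem~\ref{thm:NAH}, we may assume that $\star=\star'=\Dol$.

After pull-back by $[r]$, the family $Y\to J$ is a product over $B$. The gerbe $[r]^*\alpha$ is trivial, because $\det$ trivializes the torsor $\M'/J[r]\to\M'/J$. Hence $\K_{B\times J}(\T')$ and $\K_{B\times J}(\T)$ are, locally on $J$, pulled back from $B$. So $\Phi$ amounts to a $\Pi$-equivariant map between their restrictions to $B\times\{0\}$:
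\[\Phi_0\colon\K_B\big(\T^L_{\PGL(r)}(w)_{-\chi}\big)\longrightarrow\K_B\big(\T^L_{\SL(r)}(\chi)_w\big).\]
Taking homotopy fixed points for $n\Pi$ is the same as pulling back by $[n]$ and pushing forward to $B$. It therefore gives the map $\K_B(\T'_n)\to\K_B(\T_n)$. This operation is a finite limit, so it commutes with $\sV_z$ and with $\Gamma\varphi_{f_L}$.

Let $\F$ be the cone of $\Phi_0$. By Proposition~\ref{prop:n} and Lemma~\ref{lem:nakayama}, $\sV_z(\F)=0$ for all $z$. The constructible sheaf $c_*\varphi_{f_L}\F$ thus has zero costalks, so it vanishes. Hence $\Gamma\varphi_{f_L}(\Phi_0)$ is an equivalence. By Proposition~\ref{prop:twist}, this is the case $G=\SL(r)$. Taking homotopy fixed points for $\Pi$ gives the case $G=\GL(r)$.

For $G=\PGL(r)$, the case of $\SL(r)$ gives
\[\Kt\big(\T^{\Dol}_{\SL(r)}(w)_{-\chi}\big)\simeq\Kt\big(\T^{\Dol}_{\PGL(r)}(-\chi)_{-w}\big).\]
Passing to dual Higgs bundles changes the signs of both indices modulo $r$, which completes the proof.
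\end{proof}

The assertion on reduced categories in Theorem~\ref{thm:main} follows from Remark~\ref{rmk:trace}.

\begin{proof}[Proof of Corollary~\ref{cor:gcd}]
By Theorem~\ref{thm:NAH}, the spectrum can be computed on the Betti stack, so it depends on $C$ only through $g$. On the Dolbeault side, we can twist bundles by $\cO_C(o)$, and tensor complexes with $\det F_o$ or with $\det\Gamma(C,F)$. These equivalences replace $(\chi,w)$ by $(\chi+r,w)$, $(\chi,w+r)$ and $(\chi,w+\chi)$. Theorem~\ref{thm:dual} replaces it by $(w,-\chi)$.

So the spectrum depends only on the $\SL_2(\Z)$-orbit of $(\chi,w)\in(\Z/r)^2$. This orbit is determined by $\gcd(r,\chi,w)$. If the gcd is one, the orbit contains $(1,0)$, where the reduced category is the derived category of the smooth moduli space.
\end{proof}

\end{document}
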